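\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Triple systems with many Fano planes and rectification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantitative theorem of Freiman--Ruzsa type in which no ambient group is given. If a partial Steiner triple system on $N$ points contains $\delta N^3$ Fano planes, then $N^{2-\eps}\exp(-(\eps^{-1}\log(1/\delta))^{C})$ of its triples can be realised simultaneously as solutions of $x+y+z=0$ in a group $\F_2^m$ of order at most $2N$. The same holds for $c(\delta)N^2$ triples, with an explicit $c(\delta)>0$.

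The main step turns a rough approximate group of exponent $2$, in the sense of Gowers and Long, into a true group. The quasipolynomial bound comes from Strassen's algorithm for multiplying matrices. One of our lemmas also gives a short proof of Marton's conjecture.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

\noindent The additive structure of a set is a list of relations between its elements, and the same list may be realised in several groups. Green and Ruzsa \cite{GR} gave effective bounds for Freiman's theorem that a sparse set of residues with few sums can be \emph{rectified}, that is, realised in the integers. We ask for a rectification theorem in which there is no group to start from, only the list.

A \emph{triple system} on a set of $N$ points is a family of $3$-element subsets, any two of which share at most one point. We think of a triple as a relation $x+y+z=0$. Call the system \emph{binary} if there is an injection $\psi$ from the union of its triples into some $\F_2^m$, with $2^m\leq 2N$, such that $\psi(x)+\psi(y)+\psi(z)=0$ for every triple. A \emph{Fano plane} is a subsystem isomorphic to the system of seven such triples in $\F_2^3\setminus\{0\}$. There are at most $N^3/168$ of them. By the theorem of Veblen and Young \cite{VY}, if every pair lies in a triple and any three points not forming a triple lie in a Fano plane, then the system is binary. Our question is what survives when only a small proportion of these planes is present.

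For the triples of a subset of $\F_2^n$ this is a question about small sumsets. Ruzsa \cite{Ru} proved that a set with small sumset is dense in a coset of a subspace. The bound was improved in \cite[\S6]{GR}; see Jing, Kong and Roy \cite{JKR} for its present state. The polynomial covering version, conjectured by Marton, is a theorem of Gowers, Green, Manners and Tao \cite{GGMT}. All these proofs use long sums formed in the ambient group.

The closest work without an ambient group is that of Gowers and Long \cite{GL}. They showed that a partial Latin square with many associative triples agrees \emph{approximately}, on a dense part, with the multiplication of a metric group. They called the resulting object a rough approximate group. Green \cite{Gr} confirmed their conjecture that exact agreement with a group cannot be expected, the obstruction being a net in $\mathrm{SO}(3)$. Hrushovski and Rodr\'iguez Fanlo \cite{HR} found Lie models for such objects when covering numbers are controlled over many scales. The combinatorial problem supplies only a bounded number of scales. We show that in exponent $2$ this is enough to produce a true group.

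\begin{definition}
Let $G$ be a vector space over $\F_2$. A \emph{rough group} is a pair $(A,B)$ of subsets of $G$, both containing $0$, such that $A$ is finite and $A+A\subseteq A+B$. It has \emph{multiplicity} at most $K$ if no translate of the $R$-fold sumset $RB$ contains more than $K$ elements of $A$. Here $R$ is a sufficiently large absolute constant, and we always take $K\geq3$.
\end{definition}

\noindent One should picture $B$ as a ball and $A$ as a net. There is no restriction on the size of $B$, which may well generate $G$. In the following statements $0<\delta,\eps\leq 1/2$, and $C$ is an absolute constant.

\begin{theorem}\label{thm1}
Let $\cT$ be a triple system on $N$ points containing at least $\delta N^3$ Fano planes, and put $L=\log(2/\delta)$. Then $\cT$ has
\begin{itemize}
\item[(a)] a binary subsystem with at least $N^{2-\eps}\exp(-(L/\eps)^C)$ triples;
\item[(b)] a binary subsystem with at least $N^2\exp(-\exp(L^C))$ triples.
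\end{itemize}
\end{theorem}

\noindent Thus we obtain $N^{2-o(1)}$ triples even when $\delta=\exp(-(\log N)^c)$, for a small absolute $c>0$.

A \emph{walk} of length $m$ is a sequence of points $v_0,\dots,v_m$ for which there are triples $\{v_{i-1},v_i,c_i\}$, $1\leq i\leq m$. Its \emph{word} is $(c_1,\dots,c_m)$, and it is \emph{closed} if $v_0=v_m$. In a binary system the letters of a closed walk have sum zero, so at most $N^{m-1}$ words occur. This necessary condition plays the part of a small sumset.

\begin{theorem}\label{thm2}
The same conclusions hold if $\cT$ has at least $\delta N^2$ triples and, for each $1\leq m\leq 9$, its closed walks of length $m$ have at most $\delta^{-1}N^{m-1}$ different words.
\end{theorem}

\begin{theorem}\label{thm3}
Let $(A,B)$ be a rough group of multiplicity at most $K$.
\begin{itemize}
\item[(a)] Put $F=\exp((\eps^{-1}\log K)^C)$. There is a map $\varphi$ from $A$ to a vector space over $\F_2$, with fibres of size at most $F|A|^{\eps}$, such that $\varphi(a)+\varphi(b)+\varphi(c)$ takes at most $F$ values on the triples with $a+b+c\in B$.
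\item[(b)] There is such a map for which all these values are zero and the fibres have size at most $\exp(\exp((\log K)^C))$.
\end{itemize}
\end{theorem}

\noindent The bound in (b) cannot be lowered below $\exp(\exp(c\log K))$. Indeed, if $A=\F_2^n$ and $B=\{0,e_1,\dots,e_n\}$, then the multiplicity is at most $(n+1)^R$ and $\varphi$ must vanish. On the other hand we have not obtained polynomial bounds in Theorem \ref{thm1}, nor an analogue for groups of unbounded exponent.

In \S\ref{sec2} we pass from a triple system to a rough group. In \S\ref{sec3} we prove a form of Marton's conjecture inside rough groups. In \S\ref{sec4} we construct an approximate homomorphism from a true group into a rough one. The theorems are deduced in \S\ref{sec5}, and \S\ref{sec6} records what \S\ref{sec3} gives in a true group.

\section{Fano planes, walks and covering}\label{sec2}

\noindent Throughout this section $\cT$ satisfies the hypothesis of Theorem \ref{thm1} or Theorem \ref{thm2}, and $C$ may change from line to line. We use the idea of Gowers and Long \cite{GL} that a relation can be completed in only a few ways if it has many derivations.

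A walk is determined by its word together with any one $v_i$. Two closed walks are \emph{parallel} if they have the same word. Given $\eta$, call a closed walk in a subsystem $\cS$ \emph{rare in $\cS$} if it has fewer than $\eta^4N$ parallels in $\cS$.

\begin{lemma}\label{rare}
For every $0<\eta\leq\delta$ there is $\cS_0\subseteq\cT$ with $|\cS_0|\geq\delta N^2$ such that every $\cS\subseteq\cS_0$ has at most $\eta N^m$ rare closed walks of each length $m\leq9$.
\end{lemma}

\begin{proof}
In the case of Theorem \ref{thm2} take $\cS_0=\cT$. In the other case, for a point $o$, let $\cT_o$ consist of the triples which avoid $o$ and lie with it in a Fano plane. Then $\E_o|\cT_o|\geq28\delta N^2$. Given a closed walk in $\cT_o$, replace each $v_i$ by the third point of the triple through $v_i$ and $o$. This gives a parallel walk in $\cT$, and different $o$ give different walks.

Put $\theta=\delta\eta$. Count the closed walks in $\cT_o$ of length $m\leq 9$ having fewer than $\theta N$ parallels in $\cT$, with weight $N^{-m}$, and call the total $u_o$. By the last paragraph $\E_ou_o\leq9\theta$. So some $o$ has $|\cT_o|/N^2-3\delta u_o/\theta\geq\delta$, whence $u_o\leq\eta/3$. Take $\cS_0=\cT_o$. At most $N^{m-1}/\theta$ words belong to $\theta N$ or more closed walks of $\cT$. In any $\cS$ they account for at most $\eta^4N^m/\theta\leq\eta N^m/2$ rare walks.
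\end{proof}

\begin{lemma}\label{connect}
Let $|\cS|\geq\alpha N^2$ with $\alpha\leq1/2$. There are $\cS'\subseteq\cS$ with $|\cS'|\geq\alpha^CN^2$ and a set $O$ of at least $\alpha^CN$ points with the following property. For each point $v$ of $\cS'$ there is $\ell(v)\in\{3,4\}$ such that $v$ is joined to every $p\in O$ by at least $\alpha^CN^{\ell(v)-1}$ walks of length $\ell(v)$ in $\cS$.
\end{lemma}

\begin{proof}
Repeatedly delete the triples through any point that lies in fewer than $\alpha N/2$ of them. At least $\alpha N^2/2$ triples remain. Form the bipartite graph, on two copies of the set of points, of the pairs lying in a remaining triple. The lemma on paths of length three \cite[\S6.4]{TV} gives sets $U,O$ of size at least $\alpha^CN$ such that each $u\in U$ and $p\in O$ are joined by at least $\alpha^CN^2$ walks of length $3$.

At least $2\beta N^2$ remaining triples meet $U$, where $\beta=\alpha|U|/12N$. From these discard the ones containing a point outside $U$ that lies in fewer than $\beta N$ of them, and let $\cS'$ be what is left. Every point of $\cS'$ belongs to $U$ or has at least $\beta N$ neighbours in $U$.
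\end{proof}

Let $v_0,\dots,v_n=v_0$ be a closed walk in $\cS'$, $n\geq2$. A \emph{wheel} on it consists of a point $p\in O$ and \emph{spokes} $w_1,\dots,w_n=w_0$, where $w_i$ is a walk in $\cS$ of length $\ell(v_i)$ from $v_i$ to $p$. Its $i$th \emph{face} is the closed walk that steps from $v_{i-1}$ to $v_i$, follows $w_i$ and returns along $w_{i-1}$. A face has length at most $9$. Put $I=1+\sum_{i=1}^n(\ell(v_i)-1)$.

\begin{lemma}\label{wheel}
Suppose that $\cS\subseteq\cS_0$ and $\eta\leq\alpha^{C'M}$, with $C'$ large enough. In Lemma \ref{connect} we may arrange that every closed walk in $\cS'$ of length $2\leq n\leq M$ has at least $\alpha^{CM}N^I$ wheels in which no face is rare in $\cS$.
\end{lemma}

\begin{proof}
Call $(u,v)$ bad if, for some $m\leq9$, more than $\eta^{1/2}N^{m-2}$ rare walks of length $m$ begin with $u,v$. There are at most $9\eta^{1/2}N^2$ bad pairs, and we delete from $\cS'$ the triples containing one. A closed walk has at least $\alpha^{C(n+1)}N^I$ wheels, and now at most $n\eta^{1/2}N^I$ of them have a rare face.
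\end{proof}

Let $G$ be the vector space over $\F_2$ with the points as a basis. For a subsystem $\cS$ let $B(\cS)$ consist of $0$ and the sums $x+y+z$ over its triples.

\begin{lemma}\label{mult}
For every positive integer $r$ there is $\cS\subseteq\cT$ with $|\cS|\geq\delta^CN^2$ such that each translate of $rB(\cS)$ contains at most $\delta^{-C}$ points. Here $C$ depends on $r$.
\end{lemma}

\begin{proof}
Put $M=2r9^r$ and apply Lemma \ref{wheel} repeatedly to get $\cS_0\supseteq\cS_1\supseteq\dots\supseteq\cS_r=\cS$. The lower bounds for their sizes do not involve $\eta$, so $\eta$ may be taken to be a fixed power of $\delta$.

A \emph{diagram} is a connected loopless multigraph with one extra half-edge, the output, and possibly a second, the input, in which every vertex has degree $3$. A \emph{labelling} in a system assigns a point to each edge and half-edge so that the three labels at each vertex form a triple. Let $\beta(D)$ be the number of edges of $D$ outside a spanning tree. There are at most $N^{\beta(D)}$ labellings with a given input, since the labels of those edges determine the others as we move along the tree towards the output.

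Fix $v$, and let $v'\ne v$ be a point with $v+v'\in2rB(\cS)$. Write $v+v'$ as a sum of at most $2r$ triples. Pair off the occurrences of each point, leaving one occurrence of $v$ and one of $v'$. The component containing the latter is a diagram labelled in $\cS_r$, with $\beta\leq r$, with output $v'$, and with input $v$ if it has an input. We shall find a diagram $D$ with at most $M$ vertices that has $\delta^CN^{\beta(D)}$ labellings in $\cT$ with this input and output. There are boundedly many such diagrams, so there are at most $\delta^{-C}$ possible $v'$, and the lemma will follow.

Say that a set of labellings of $D$ has \emph{density $\gamma$ with frozen set $F$} if $D-F$ is connected, the labellings agree on the edges in $F$ and on the half-edges, and there are at least $\gamma N^{\beta(D)-|F|}$ of them. Our single labelling has density $1$ when $F$ is the complement of a spanning tree. It suffices to remove one edge from $F$ while passing from $\cS_j$ to $\cS_{j-1}$, multiplying the number of vertices by at most $9$, and multiplying the density by at least $\delta^C$.

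Take $e\in F$ and a cycle through $e$ containing no other edge of $F$, of length $n$ say. In each labelling its edges spell a closed walk in $\cS_j$, whose word is carried by the third edges or half-edges at its vertices. Keep a proportion $2^{-n}$ of the labellings for which the numbers $\ell(v_i)$ are the same. Replace the cycle by $n$ cycles, one for each face of a wheel, with one vertex for each step of that face. The vertex for the step $v_{i-1}v_i$ receives the old third edge or half-edge. Each step of a spoke occurs in two faces, and we join the two corresponding vertices. The inserted graph is connected and has $\beta=1+\sum\ell(v_i)=I+n$. So, with frozen set $F\setminus\{e\}$, the quantity $\beta-|F|$ increases by $I+n$.

To label the inserted graph choose a wheel with no rare face, and then a parallel of each face. This gives at least $\delta^CN^{I+n}$ labellings in $\cS_{j-1}$ for each old one. They are distinct, because the words of the spokes determine the wheel. Different old labellings give different new ones, because the frozen label of $e$ and the word determine the labels on the deleted cycle.
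\end{proof}

\begin{lemma}\label{torough}
There are $\cS'\subseteq\cT$ with $|\cS'|\geq\delta^CN^2$, a rough group $(A,B')$ of multiplicity at most $\delta^{-C}$ with $|A|\leq\delta^{-C}N$, and a map $a$ from the points of $\cS'$ to $A$ with fibres of size at most $\delta^{-C}$, such that $a(x)+a(y)+a(z)\in B'$ for every triple of $\cS'$.
\end{lemma}

\begin{proof}
Take $\cS$ from Lemma \ref{mult} with $r=200R+32$, and put $B=B(\cS)$. Four applications of Lemma \ref{connect} give $\cS=\cS^0\supseteq\dots\supseteq\cS^4=\cS'$. Any two points of $\cS^{j+1}$, equal or not, are joined in $\cS^j$ by $\delta^CN^{\ell-1}$ walks of some length $\ell\leq8$. Let $X$ be the set of points of $\cS'$.

If $m\leq5$ and $x_1,\dots,x_m\in X$, then for some $\ell\leq7m$ there are $\delta^CN^{\ell-1}$ sequences $(c_1,\dots,c_\ell)$ of points of $\cS^{5-m}$ with
\[ c_1+\dots+c_\ell\in x_1+\dots+x_m+8(m-1)B. \]
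This is trivial for $m=1$. To increase $m$, replace $c_\ell$ by the word of a walk from $c_\ell$ to $x_{m+1}$, which determines $c_\ell$, and keep the most popular length.

Call a set \emph{separated} if no two of its elements differ by an element of $64B$. The elements of a separated subset of $mX$ have disjoint sets of sequences, so there are at most $\delta^{-C}N$ of them. If they lie in one translate of $200RB$ there are at most $\delta^{-C}$, since then $c_1,\dots,c_{\ell-1}$ leave at most $\delta^{-C}$ choices for $c_\ell$.

Let $A\ni0$ and $X_0$ be maximal separated subsets of $2X$ and $X$. Then $|X_0|\geq\delta^CN$. Let $T\subseteq4X$ be maximal such that no two elements differ by an element of $2X+64B$. The sums $t+x$ with $t\in T$, $x\in X_0$ are distinct and separated, so $|T|\leq\delta^{-C}$. By maximality $A+A\subseteq T+A+128B$. Fix $x_0\in X$, choose $a(x)\in A\cap(x+x_0+64B)$, and put $B'=(T\cup\{0,x_0\})+200B$. The set $RB'$ is covered by $\delta^{-C}$ translates of $200RB$, and all the assertions follow.
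\end{proof}

\section{Entropy and random linear forms}\label{sec3}

\noindent From now on $(A,B)$ is a rough group of multiplicity at most $K$, and $\kappa=\log K$. Implied constants are absolute and do not depend on $R$, which is chosen to exceed every $O(1)$ that occurs in an expression $O(1)B$.

Fix a \emph{rounding} $\rho$, that is, a map to $A$ with $\rho(g)\in g+(m-1)B$ whenever $g\in mA$. A product of rough groups is a rough group, with multiplicities multiplying, and we round each coordinate separately. A finite vector space $\Theta$ over $\F_2$ is a rough group with $B=\{0\}$, and as a factor it does not change the multiplicity.

Random variables in $G$ will take values in $mA$ with $m=O(1)$. \emph{Their entropies, joint or conditional, always mean those of their roundings.} If $Y\in X_1+\dots+X_n+O(1)B$ with $n=O(1)$, then
\begin{equation}\label{det}
H(Y\mid X_1,\dots,X_n)\leq\kappa.
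\end{equation}
Taking independent copies, put
\[ d[X;Y]=H(X+Y)-\tfrac12H(X)-\tfrac12H(Y),\qquad \|X\|_Y=H(X+Y)-H(Y). \]
Write $d[X]=d[X;X]$, and let $d[X\mid Q]$ be the average of $d[\,\cdot\,]$ over the conditional laws of $X$ given $Q$. By \eqref{det},
\begin{equation}\label{basic}
H(X)\leq H(X+Y)+\kappa,\qquad |H(X)-H(Y)|\leq2d[X;Y]+2\kappa.
\end{equation}
The next inequalities are standard in a true group \cite{GGMT,Tao}.

\begin{lemma}\label{calc}
The following hold up to errors $O(\kappa)$.
\begin{itemize}
\item[(i)] $d[X;Z]\leq d[X;Y]+d[Y;Z]$.
\item[(ii)] $\|U+V\|_Y\leq\|U\|_Y+\|V\|_Y+d[Y]$ for any joint law of $U,V$.
\item[(iii)] For any joint law of $X,Y$, with $Q=\rho(X+Y)$, we have $H(X\mid Q)=H(X,Y)-H(Q)$ and
\[ \tfrac12d[X\mid Q]\leq3I(X;Y)+2H(Q)-H(X)-H(Y). \]
\end{itemize}
\end{lemma}

\begin{proof}
We omit errors $O(\kappa)$, all of which come from \eqref{det}. If each of $P,P'$ determines $W$, then $H(P,P')+H(W)\leq H(P)+H(P')$. When $Y$ is independent of $(X,Z)$, the choice $P=(X+Y,Y+Z)$, $P'=(X,Z)$ gives
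\[ H(X+Z)+H(Y)\leq H(X+Y)+H(Y+Z), \]
and hence (i). Let $Y'$ be another independent copy of $Y$. The same inequality bounds $H(U+V+Y')+H(Y)$ by $H(U+Y)+H(V+Y+Y')$. The choice $P=(V,Y+Y')$, $P'=(V+Y,Y')$ bounds $H(V+Y+Y')+H(Y)$ by $H(V+Y)+H(Y+Y')$. Together these give (ii).

For (iii) take copies $(X_1,Y_1)$, $(X_2,Y_2)$ that are independent given $Q$, and put $D=X_1+Y_2\in X_2+Y_1+O(1)B$. Each of $(D,X_1)$ and $(D,Y_1)$ has entropy at most $H(X)+H(Y)$, and together they have entropy $2H(X,Y)-H(Q)$. So $H(D)\leq2I(X;Y)+H(Q)$. Subtracting $H(X,Y)-H(Q)$ bounds the average distance between the conditional laws of $X$ and $Y$. Now apply (i).
\end{proof}

The next lemma combines two known ideas. Lupanov \cite{Lu} evaluates $k$ linear forms in $k$ variables with $o(k^2)$ additions, by tabulating short sums. The area theorem of coding theory \cite{RU} distributes a total entropy over a monotone sequence of conditional entropies.

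\begin{lemma}\label{contract}
Let $X$ take values in $A$, and let $d\geq\max(d[X],0)$. There is $X'$ with values in $A$ such that $d[X']\leq d/4+O(\kappa)$ and $d[X;X']=O(d+\kappa)$.
\end{lemma}

\begin{proof}
Put $b=6000$, $\ell=2^b$, $k=b\ell$ and $H=H(X)$. Let $\mathbf X=(X_1,\dots,X_k)$ consist of independent copies of $X$, divided into $\ell$ blocks of length $b$. For each subset $J$ of each block put $U_J=X_J'+\sum_{i\in J}X_i$, where the $X'_J$ are further independent copies. Let $U$ be the collection of the $\rho(U_J)$. These are independent given $\mathbf X$, so Lemma \ref{calc}(ii) gives $I(\mathbf X;U)\leq\ell2^b\cdot2bd+O(\kappa)$. Any subset sum $Z$ of $\mathbf X$ is a sum of $\ell$ of the $U_J$ and $\ell$ of the $X_J'$, so $H(Z\mid U)\leq H+2\ell d+O(\kappa)$. Hence any $i\leq k$ subset sums satisfy
\begin{equation}\label{budget}
H(Z_1,\dots,Z_i)\leq iH+\Delta,\qquad\Delta=4k^2d/b+O(\kappa).
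\end{equation}

Now let $W$ be uniform in $\mathrm{GL}_k(\F_2)$, let $(Z_1,\dots,Z_k)=W\mathbf X$, and put $h_i=H(Z_i\mid W,Z_1,\dots,Z_{i-1})$. The rows of $W$ are exchangeable, so $h_1\geq\dots\geq h_k$. Also $\sum h_i\geq kH-O(\kappa)$. Put $m=k/3$. After enlarging the error term in $\Delta$, \eqref{budget} gives
\[ H-\Delta/m\leq h_{2m}\leq h_m\leq H+\Delta/m. \]
So for some $m\leq j<2m$ we have $h_j-h_{j+1}\leq2\Delta/m^2=72d/b+O(\kappa)$.

Let $P=(W,\rho Z_1,\dots,\rho Z_{j-1})$. Adding one row to another preserves the law of $W$. Thus, given $P$, each of $Z_j$, $Z_{j+1}$ and $Z_j+Z_{j+1}$ has entropy $h_j$, while $I(Z_j;Z_{j+1}\mid P)=h_j-h_{j+1}$. With $Q=(P,\rho(Z_j+Z_{j+1}))$, Lemma \ref{calc}(iii) gives
\[ d[Z_j\mid Q]\leq432d/b+O(\kappa),\qquad H(Z_j\mid Q)\geq H-O(d+\kappa). \]
Every subset sum has $\|Z\|_X=O(d+\kappa)$, so the conditional laws of $Z_j$ have average distance $O(d+\kappa)$ from $X$. Distances are at least $-\kappa$. By Markov's inequality there is therefore a value of $Q$ at which both quantities are at most three times their averages, up to $O(\kappa)$. Let $X'$ be $\rho(Z_j)$ conditioned on this value.
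\end{proof}

We need Ruzsa's covering argument in the following form. If $\emptyset\neq S\subseteq A$, $D\subseteq O(1)A$ and $|\rho(D+S)|\leq L|S|$, then
\begin{equation}\label{cover}
D\subseteq S+S+T+O(1)B\quad\text{with }|T|\leq KL.
\end{equation}
Indeed, each $\rho(t+S)$ has at least $|S|/K$ elements, and we take $T\subseteq D$ maximal such that these sets are disjoint.

Call a nonempty $\Gamma\subseteq A$ \emph{nearly closed} if $\Gamma+\Gamma\subseteq\Gamma+T+C_0B$ with $|T|\leq K^{C_0}$, where $C_0$ is the absolute constant provided by the next proof. Write $U_\Gamma$ for a uniform element of $\Gamma$. Then $d[U_\Gamma]=O(\kappa)$. Our passage from random variables to sets follows \cite{GMT}.

\begin{lemma}\label{pfr}
Let $X$ take values in $A$, with $d[X]\leq D$ and $D\geq\kappa$. There is a nearly closed $\Gamma$ with $d[X;U_\Gamma]=O(D)$.
\end{lemma}

\begin{proof}
As long as $d[X]$ exceeds a large multiple of $\kappa$, Lemma \ref{contract} halves it. The distances moved form a geometric series, so we reach $Y$ with $d[Y]=O(\kappa)$ and $d[X;Y]=O(D)$.

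Let $Y'$ be an independent copy of $Y$, and let $\mu_y$ and $\mu$ be the laws of $\rho(y+Y')$ and $\rho(Y+Y')$. The relative entropy $D(\mu_Y\|\mu)$ has mean at most $d[Y]+\kappa$. So there is a set $S\subseteq A$, of probability $p\geq1/2$, on which $D(\mu_y\|\mu)=O(\kappa)$. Any $S$-valued $U$ independent of $Y'$ satisfies
\[ \|U\|_Y\leq I(U;\rho(U+Y'))\leq\E D(\mu_U\|\mu)=O(\kappa). \]
Let $H_1,H_0$ be the entropies of $Y$ conditioned to lie in $S$ and outside $S$. Then
\[ H(Y)\leq pH_1+(1-p)H_0+\log2,\qquad H(Y+Y')\geq pH(Y)+(1-p)H_0-\kappa. \]
Subtracting, we get $\log|S|\geq H_1\geq H(Y)-O(\kappa)$.

By Lemma \ref{calc}(ii) and \eqref{basic}, a sum of five $S$-valued variables has entropy at most $H(Y)+O(\kappa)$, whatever their joint law. Hence $|\rho(5S)|\leq K^{O(1)}|S|$. By \eqref{cover} the set $\Gamma=\rho(S+S)$ is nearly closed. Finally $U_\Gamma$ is the rounding of a sum of two $S$-valued variables and $|\Gamma|\geq|S|/K$, so $d[Y;U_\Gamma]=O(\kappa)$.
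\end{proof}

\begin{lemma}\label{fibre}
Suppose that $A=A_1\times A_2$ is a product of rough groups.
\begin{itemize}
\item[(i)] For independent $X=(X_1,X_2)$, $Y=(Y_1,Y_2)$ in $A$,
\[ d[X_1;Y_1]+\E\, d[(X_2\mid X_1);(Y_2\mid Y_1)]\leq d[X;Y]. \]
Hence $|H(X_1)-H(Y_1)|$ and $|H(X_2\mid X_1)-H(Y_2\mid Y_1)|$ are at most $2d[X;Y]+O(\kappa)$, and $d[X_1]$ and $d[X_2\mid X_1]$ are at most $2d[X]+O(\kappa)$.
\item[(ii)] If $\Gamma$ is nearly closed, with projection $\pi\Gamma$ to $A_1$, then each fibre of $\Gamma$ over $A_1$ has at most $K^{O(1)}|\Gamma|/|\pi\Gamma|$ elements.
\end{itemize}
\end{lemma}

\begin{proof}
The inequality in (i) says that $H(X+Y)\geq H(X_1+Y_1)+H(X_2+Y_2\mid X_1,Y_1)$. The consequences follow from \eqref{basic} and Lemma \ref{calc}(i). For (ii), choose one element of $\Gamma$ over each point of $\pi\Gamma$ and add it to each element of the given fibre. A rounded sum arises at most $K^2$ times, and there are at most $K^{O(1)}|\Gamma|$ rounded sums.
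\end{proof}

\section{Finding an approximate homomorphism}\label{sec4}

\noindent For $u\in A^a$ we would like the map $M\mapsto Mu$, defined on the true group of $a\times a$ matrices over $\F_2$, to be nearly additive. It has $a^2$ bits of input. Each rounding costs entropy $\kappa$, so the $a^2$ additions of the usual evaluation cost more than the map is worth. We therefore evaluate $M$ on $a$ vectors at once by fast matrix multiplication, and then isolate one vector.

Put $m=2^{25}$ and $q=7^{25}$. By Strassen \cite{St} there are linear forms $\alpha_s,\beta_s$ and scalars $\gamma_{iks}$ over $\F_2$ such that
\[ (MX)_{ik}=\sum_{s=1}^q\gamma_{iks}\,\alpha_s(M)\beta_s(X) \]
for $m\times m$ matrices. Let $a=m^t$, $M\in\F_2^{a\times a}$ and $X\in A^{a\times a}$. Put $F_0(M,X)=MX$. For $t\geq1$ regard $M$ and $X$ as $m\times m$ arrays of blocks, and put
\[ F_t(M,X)_{ik}=\rho\Big(\sum_s\gamma_{iks}F_{t-1}\big(\alpha_s(M),\rho\beta_s(X)\big)\Big). \]
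Define $G_t$ in the same way from the usual formula with $m^3$ products. It treats each column separately, so $G_t(M,u)$ makes sense for $u\in A^a$. We drop the subscript $t$ when we can. Columns are indexed by $[m]^t$, and $X^P$ denotes the columns of $X$ in a set $P$.

Say that a matrix-valued function has \emph{complexity} at most $e$ if its rounding takes at most $K^e$ values. Suppose that each of the $n$ entries of a function lies within $O(1)B$ of a fixed sum of $O(1)$ entries of functions of complexities $e_1,e_2,\dots$. Then its complexity is at most $n+\sum e_i$.

\begin{lemma}\label{circuit}
Fix $M$ and $M'$.
\begin{itemize}
\item[(i)] $F(M,X)+F(M',X)+F(M+M',X)$ has complexity $O(q^t)$.
\item[(ii)] So does $F(M,X)+F(M,X')+F(M,X'')$, on the triples for which $X+X'+X''$ has entries in $O(1)B$.
\item[(iii)] If $P\subseteq[m]^t$ is defined by a condition on one digit, then $F(M,X)^P$ differs by a function of complexity $O(q^t)$ from a function of $X^P$ with entries in $A$.
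\item[(iv)] $F(M,X)+G(M,X)$ has complexity $O(a^3)$, and \textup{(i)}, \textup{(ii)} hold for $G$ with $O(a^3)$ in place of $O(q^t)$.
\end{itemize}
\end{lemma}

\begin{proof}
In (i) the complexities satisfy $e_0=0$ and $e_t\leq qe_{t-1}+m^{2t}$, so $e_t=O(q^t)$. For (ii) let $e_t$ bound the complexity on the triples with any one prescribed value of $\rho(X+X'+X'')$. For each $s$ the corresponding value at the next level has at most $K^{m^{2t-2}}$ possibilities. Hence $e_0=0$ and $e_t\leq q(e_{t-1}+m^{2t-2})+m^{2t}$. At most $K^{a^2}$ prescribed values are relevant, and (ii) follows. Both arguments apply to $G$ with $m^3$ in place of $q$.

By $O(1)$ applications of (i) and (ii) we may expand each term $F_{t-1}(\alpha_s(M),\rho\beta_s(X))$ bilinearly. Strassen's identity then shows that the matrix with blocks
\[ F_t(M,X)_{ik}+\sum_lF_{t-1}(M_{il},X_{lk}) \]
has complexity $O(q^t)$. This proves (iii) for the first digit. It also gives the recursion $e_t\leq m^3e_{t-1}+O(q^t)$ for $F+G$, which proves (iv). For a later digit we have $P=[m]\times P'$, and $\rho\beta_s(X)^{P'}$ is a function of $X^P$. So (iii) follows from the recursion $e_t\leq qe_{t-1}+m^{2t}$.
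\end{proof}

To isolate a column, choose for each $l\leq t$, independently and uniformly, a set $S_l\subseteq[m]$ of size $m/2$ and a digit $j_l\notin S_l$. Put $j=(j_1,\dots,j_t)$. Let $S$ consist of the $i\ne j$ such that $i_l\in S_l$ at the first place $l$ where $i$ and $j$ differ. A \emph{box} is a product of subsets of $[m]$.

\begin{lemma}\label{isolate}
Let $z^i$, $i\in[m]^t$, be random variables with $H(z^P)\leq n|P|+\Delta$ for every box $P$. Then
\[ \E_{j,S}H(z^j\mid z^S)\leq n+(2/m)^t\Delta. \]
If also $z^i$ determines $x^i$, and the $x^i$ are independent of entropy $n$, then
\[ \E_{j,S}H(x^j\mid z^S)\geq n-t(2/m)^t\Delta. \]
\end{lemma}

\begin{proof}
Let $Z_l$ consist of the first $l$ choices and the $z^i$ for those $i\in S$ that differ from $j$ in the first $l$ places. For $P\subseteq[m]^{t-l}$ write $z_l^P=z^{(j_1,\dots,j_l)\times P}$, and put $\Delta_l=(2/m)^l\Delta$. We claim that $H(z_l^P\mid Z_l)\leq n|P|+\Delta_l$ for every box $P$.

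Assume this for $l$, and let $P\subseteq[m]^{t-l-1}$ be a box. Order $[m]$ at random, taking $S_{l+1}$ to be the first half and $j_{l+1}$ the next element. Consider the entropy of $z_l^{\{i\}\times P}$ given $Z_l$ and its predecessors in this order. Its average is nonincreasing in the position of $i$, and the first $m/2$ averages add up to at most $mn|P|/2+\Delta_l$. So the next is at most $n|P|+\Delta_{l+1}$. Further conditioning only lowers it, and the claim follows.

Let $x_l$ consist of the $x^i$ with $i$ beginning $j_1,\dots,j_l$, and put $v_l=m^{t-l}n-H(x_l\mid Z_l)$, so that $v_0=0$. Describe $x_l$ by giving $z$ on the blocks indexed by $S_{l+1}$, and then $x$ on each of the other $m/2$ blocks. By the claim,
\[ m^{t-l}n-v_l\leq\tfrac12m^{t-l}n+\Delta_l+\tfrac12m\,(m^{t-l-1}n-v_{l+1}). \]
Thus $v_{l+1}\leq(2/m)(v_l+\Delta_l)$, and $v_t\leq t\Delta_t$.
\end{proof}

\begin{lemma}\label{patch}
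Let $a=m^t$ with $t\geq1$, and put $E=a^{1.9}\kappa$. Let $D\subseteq A$ satisfy $|D|\leq K^{-Ca^3}|A|$. There are a random matrix $M\in\F_2^{a\times a}$ and a function $f$ from its support to $A^a$ such that
\[ H(M)\geq a^2\log2-O(E),\qquad d[(M,f(M))]=O(E), \]
and $f(M_1)+f(M_2)\notin(D+3B)^a$ whenever $M_1\ne M_2$.
\end{lemma}

\begin{proof}
We work in powers of $A$, where the errors of \S\ref{sec3} are $O(a\kappa)=O(E)$. Let $X$ be uniform in $A^{a\times a}$ and put $n=a\log|A|$. Write $w_M^i=(X^i,F(M,X)^i)$.

By Lemma \ref{circuit}(iii), $H(w_M^P\mid X^P)=O(q^t\kappa)$ when $P$ is defined by one digit. Since the columns of $X$ are independent, any variable $w$ satisfies $H(w\mid X^{P\cap P'})\leq H(w\mid X^P)+H(w\mid X^{P'})$. So for every box
\begin{equation}\label{box}
H(w_M^P)\leq n|P|+O(tq^t\kappa).
\end{equation}
This used only the independence of the columns. It therefore applies to $\rho(X+X')$, where $X'$ is an independent copy of $X$. By Lemma \ref{circuit}(ii), \eqref{box} then holds for $\rho(w_M(X)+w_M(X'))$ too. For a pair $M,M'$ put $M''=M+M'$. The bound \eqref{box} holds likewise for the triple $(w_M,w_{M'},w_{M''})$. By Lemma \ref{circuit}(i) it holds with $n=0$ for
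\[ e=\rho\big(F(M,X)+F(M',X)+F(M'',X)\big). \]

Apply Lemma \ref{isolate} to these four families, noting that $t^2(2q/m)^t=O(a^{1.9})$. It shows that each of the following has average $O(E)$ over $(j,S)$:
\begin{gather}
H(w_M^j\mid X^j,w_M^S),\quad n-H(X^j\mid w_M^S),\quad \E\,d[(w_M^j\mid w_M^S);(w_M^j\mid w_M^S)],\label{single}\\
n-H(X^j\mid w_M^S,w_{M'}^S,w_{M''}^S,e^j).\label{pair}
\end{gather}
In the last term of \eqref{single} the two conditioning values are independent. All these quantities are at least $-O(a\kappa)$. By Markov's inequality we can fix $(j,S)$ so that at least half of the pairs $(M,M')$ are \emph{good}, meaning that \eqref{pair} is $O(E)$ and that the quantities \eqref{single} are $O(E)$ for each of $M,M',M''$.

Let $M$ be one of these three matrices for a good pair. One of the conditional laws of $w_M^j$ has average distance $O(E)$ from the others, and so it has $d[\,\cdot\,]=O(E)$. Lemma \ref{pfr} gives a nearly closed $\Gamma_M\subseteq A^a\times A^a$ with
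\begin{equation}\label{near}
\E\,d[(w_M^j\mid w_M^S);U_{\Gamma_M}]=O(E).
\end{equation}
By \eqref{basic} and Lemma \ref{fibre}(i), $\Gamma_M$ has at most $e^{n+O(E)}$ elements and its first projection has at least $e^{n-O(E)}$. So its fibres have size $e^{O(E)}$, by Lemma \ref{fibre}(ii). Let $V_M(u)$ be the set of $v\in A^a$ such that $(u,v)$ lies in $\Gamma_M+\Gamma_M+(3B)^{2a}$ and is the rounded sum of two values of $w_M^j$. Then $|V_M(u)|\leq e^{O(E)}$.

Fix a good pair. Let $\tau$ consist of the conditioning in \eqref{pair} together with $\rho(w_M^j+U_{\Gamma_M})$ and its analogues for $M'$ and $M''$, formed with independent uniform elements. By \eqref{near}, each of these three variables adds $O(E)$ to the information about $X$. So $H(X^j\mid\tau)\geq n-O(E)$. Take two copies $X,\widehat X$ that are independent given $\tau$. Then $u=\rho(X^j+\widehat X^j)$ takes at least $e^{-O(E)}|A|^a$ values. Since the copies share $\tau$, for each such $u$ there are
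\[ v\in V_M(u),\quad v'\in V_{M'}(u),\quad v''\in V_{M''}(u)\quad\text{with}\quad v+v'+v''\in(O(1)B)^a. \]
Now choose $u\in A^a$ uniformly, and choose $f(M)\in V_M(u)$ uniformly and independently whenever this set is defined and nonempty. Call $(M,M')$ \emph{additive} if $f(M)+f(M')+f(M'')\in(O(1)B)^a$. The expected proportion of additive pairs is at least $e^{-O(E)}$.

We next discard the $u$ for which the last assertion of the lemma could fail. Let $M_1\neq M_2$ and $v_i\in V_{M_i}(u)$. By Lemma \ref{circuit}(iv), $\rho(v_1+v_2+G(M_1+M_2,u))$ lies in a set of size $K^{O(a^3)}$ that does not depend on $u$. So if $v_1+v_2\in(D+3B)^a$, each entry of $G(M_1+M_2,u)$ is confined to $K^{O(a^3)}|D|$ values. Take $(i,l)$ with $(M_1+M_2)_{il}=1$. When the other coordinates of $u$ are fixed, the $i$th entry determines $u_l$ up to $K^t$ possibilities. Summing over $M_1,M_2$, we discard a proportion at most $K^{O(a^3)}|D|/|A|$ of the $u$. This is negligible if $C$ is large. Hence we can fix $u$ and $f$ so that the last assertion holds and a proportion $e^{-O(E)}$ of the pairs is additive.

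Let $(M,M')$ be a uniform additive pair. The variables $(M,f(M))$ and $(M',f(M'))$ have joint entropy at least $2a^2\log2-O(E)$. Each of them, and their sum, has entropy at most $a^2\log2+a\kappa$. Lemma \ref{calc}(iii) and Markov's inequality give a conditional law of $M$ with the required properties.
\end{proof}

\section{Completing the proofs}\label{sec5}

\noindent A \emph{model} is a nearly closed subset $\Gamma$ of $\Theta\times A$, where $\Theta$ is any finite vector space over $\F_2$. Let $s(\Gamma)$ be the size of its projection to $A$, and $h(\Gamma)$ the size of its largest fibre over $\Theta$.

\begin{lemma}\label{model}
For every $\lambda\geq2$ there is a model with $s\geq|A|\exp(-(\lambda\kappa)^{O(1)})$ and $h\leq|A|^{1/\lambda}$.
\end{lemma}

\begin{proof}
Choose a model $\Gamma$ for which $\Phi=\log s-\lambda\log h$ is largest. This is possible because $\Phi$ takes finitely many values. The model $\{0\}$ shows that $\Phi\geq0$, so $h\leq|A|^{1/\lambda}$. By Lemmas \ref{pfr} and \ref{fibre}, every random variable $(\theta,x)$ in any $\Theta\times A$ satisfies
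\begin{equation}\label{max}
H(x)-\lambda H(x\mid\theta)\leq\Phi+O\big(\lambda(d[(\theta,x)]+2\kappa)\big).
\end{equation}

Let $a$ be the least power of $m$ exceeding $(C\lambda\kappa)^{10}$, and put $E=a^{1.9}\kappa$. We suppose that $s\leq K^{-C'a^3}|A|$, with $C'$ large, and derive a contradiction. Let $(\theta,x)$, with $x\in A^a$, consist of $a$ independent copies of $U_\Gamma$. Then $d[(\theta,x)]=O(a\kappa)$ and $H(x\mid\theta)\leq a\log h$, while $H(x)\geq a\log s-O(a\kappa)$ by Lemma \ref{fibre}(ii). The rounded sum of any two values of $x$ lies in $D^a$, for a set $D$ of size $K^{O(1)}s$.

Take $(M,f(M))$ from Lemma \ref{patch}, independent of $(\theta,x)$, and replace $(\theta,x)$ by $((\theta,M),\rho(x+f(M)))$. The new $x$ determines $M$, so $H(x)$ increases by at least $a^2\log2-O(E)$. The entropy $H(x\mid\theta)$ does not increase, and $d[(\theta,x)]$ increases by $O(E)$. The set $D$ grows by a factor at most $Ka4^{a^2}$. If $C'$ is large we can therefore do this $a$ times.

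Now apply Lemma \ref{pfr} in $\Theta\times A^a$, followed by Lemma \ref{fibre}(i). We obtain $(\theta,x)$ with $d[(\theta,x)]=O(a\kappa)$ and
\[ H(x)-\lambda H(x\mid\theta)\geq a\Phi+a^3\log2-O(\lambda aE). \]
By Lemma \ref{fibre}(i), $d[(\theta,x_i)\mid x_1,\dots,x_{i-1}]=O(a\kappa)$ for each $i$. Apply \eqref{max} to these conditional laws, average, and sum over $i$. By the chain rule the left side above is at most $a\Phi+O(\lambda a^2\kappa)$. Hence $a^3=O(\lambda a^{2.9}\kappa)$, contrary to the choice of $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
(a) Take $\Gamma$ from Lemma \ref{model} with $\lambda=1/\eps$, and let $S$ be its projection to $A$. We write $F$ for any quantity of the form $\exp((\lambda\kappa)^{O(1)})$. By \eqref{cover}, and since $\Gamma$ is nearly closed, $A\subseteq S+T+O(1)B$ with $|T|\leq F$. For $a\in A$ choose $(\theta(a),x(a))\in\Gamma$ with $a\in x(a)+T+O(1)B$.

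Put $Z=\{\theta+\theta':(\theta,x),(\theta',x)\in\Gamma\text{ for some }x\}$. Fix $g\in G$ and $1\leq j\leq4$. Since $\Gamma$ is nearly closed and $A$ has multiplicity at most $K$, the set of $\theta$ with $(\theta,g)\in j\Gamma+(\{0\}\times O(1)B)$ is covered by $K^{O(1)}$ translates of $Z$. In particular this is true of $Z+Z$. It also follows that the sums $\theta(a)+\theta(b)+\theta(c)$ with $a+b+c\in B$ are covered by $F$ translates of $Z$.

By \cite{GGMT}, a set $Z\subseteq\F_2^n$ with $|Z+Z|\leq K^{O(1)}|Z|$ is covered by $K^{O(1)}$ cosets of a subspace $U$ with $|U|\leq|Z|$. One coset contains at least $K^{-O(1)}|U|$ elements of $Z$. By Ruzsa's covering argument $U$ is then covered by $K^{O(1)}$ translates of $Z+Z$, and so of $Z$. Put $\varphi(a)=\theta(a)+U$. The sums in question take at most $F$ values. If $\theta(a)\in u+Z$ then $(u,x(a))\in3\Gamma$, which leaves $K^{O(1)}h$ choices for $x(a)$ and $Fh$ choices for $a$. So the fibres of $\varphi$ have size at most $F|A|^\eps$.

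(b) Let $H$ be the smallest subset of $A$ that contains $0$ and satisfies $A\cap(H+H+5B)\subseteq H$. Then $(H,5B)$ is a rough group. After multiplying $R$ by $5$ we may apply (a) to it with $\eps=1/2$. The $F$ exceptional values span a subspace of size at most $2^F$. Its inverse image under $\varphi$ has the two properties defining $H$, so it is all of $H$. Therefore $|H|\leq2^FF|H|^{1/2}$, that is, $|H|\leq4^FF^2$.

For $a,a'\in A$ write $a\sim a'$ if $a+a'\in H+B$. This already holds if $a+a'\in H+H+4B$, for then $\rho(a+a')\in H$. It follows that $\sim$ is an equivalence relation, and that when $a+b+c\in B$ the classes of $a$ and $b$ determine that of $c$. The resulting operation on classes is commutative and has identity $0$, and every class is its own inverse. It is associative, because the two ways of adding three elements differ by an element of $4B$. So the classes form a vector space over $\F_2$. Each has at most $K|H|$ elements, and the quotient map is as required.
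\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Compose the map of Lemma \ref{torough} with a map from Theorem \ref{thm3}, using $\eps/3$ for $\eps$ in case (a). Keep the triples on which the sum of the three images takes its most popular value, and add that value to the map. We obtain a map $\chi$ with fibres of size at most $\Lambda$, and $N^2/F$ triples on which $\chi$ sums to zero. In case (a) we may take $F=\exp((L/\eps)^{O(1)})$ and $\Lambda=FN^{\eps/3}$. In case (b) we may take $F=\delta^{-O(1)}$ and $\Lambda=\exp(\exp(L^{O(1)}))$. It suffices to find a binary subsystem with $\gg N^2/(F\Lambda)^3$ triples.

If $N<2F\Lambda$, a single triple will do. Otherwise at least half of our triples contain no zero of $\chi$, and so have three distinct images. Choose $m$ with $N<2^m\leq2N$, and let $\psi$ be the composition of $\chi$ with a uniformly random linear map to $\F_2^m$. Retain each point independently with probability $p=1/100\Lambda$. Given that the three points of such a triple are retained, the probability that one of them has the same $\psi$-value as another retained point is at most $3p(\Lambda+1)+3\cdot2^{-m}<0.9$. So for some choice at least $p^3N^2/20F$ triples are retained without such a coincidence. They form a binary system.
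\end{proof}

\section{Sets with small sumset in a true group}\label{sec6}

\noindent Lemma \ref{contract} does not rely on Marton's conjecture, and it gives another proof of the entropy form of the theorem of \cite{GGMT}, with a much worse constant. The form for sets follows as in that paper.

\begin{theorem}[Gowers, Green, Manners and Tao]
For every random variable $X$ in $\F_2^n$ there is a subspace $V$ with $d[X;U_V]=O(d[X])$.
\end{theorem}

\begin{proof}
Take $A=\F_2^n$ and $B=\{0\}$. Then \eqref{det} holds with $\kappa=0$, and hence so does Lemma \ref{contract}. Iterating it gives variables $X_i$ with $d[X_i]\leq4^{-i}d[X]$ and $d[X;X_i]=O(d[X])$. A subsequence of their laws converges to that of some $Y$ with $d[Y]=0$. For an independent copy $Y'$, the sum $Y+Y'$ is then independent of $Y'$. So the law of $Y$ is invariant under all differences of points of its support, which means that $Y$ is uniform on a coset of a subspace.
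\end{proof}

\end{document}
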